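\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{trm}{Theorem}[section]
\newtheorem{prop}[trm]{Proposition}
\newtheorem{lemma}[trm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}

\title{Extremals for Adams-type inequalities of every order\\ on open sets of finite measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the sharp Adams inequality in $W^{m,n/m}_0(\Omega)$ has an extremal function for all $1\le m<n$ and for every open set $\Omega\subseteq\R^n$ of finite measure. The same is true for every fractional order $s\in(0,n)$, and for the improved inequalities in which $\alpha\|u\|_{n/s}^{n/s}$ is subtracted from the energy, in the whole range $\alpha<\lambda_1(\Omega)$. Nothing is assumed about $\partial\Omega$. The proof glues the two limit profiles of a concentrating sequence at a finite scale, which is selected by averaging.
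\end{abstract}

\section{Introduction}
Let $n\ge1$, $0<s<n$, $p=\frac ns$ and $q=\frac n{n-s}$, and let $\Omega\subseteq\R^n$ be a nonempty open set of finite measure. We write $D^s$ for either of the operators
$$(-\Delta)^{\frac s2}\quad(\text{case } i=0),\qquad \nabla(-\Delta)^{\frac{s-1}2}\quad(\text{case } i=1).$$
We write $X$ for either of two subspaces of the Bessel potential space $H^{s,p}(\R^n)$: the closure $H^{s,p}_0(\Omega)$ of $C_c^\infty(\Omega)$, or the space $\tilde H^{s,p}(\Omega)$ of functions vanishing a.e.\ outside $\Omega$. With $\|\cdot\|_p$ denoting the norm of $L^p(\R^n)$, set
$$J_\beta(u):=\int_\Omega e^{\beta|u|^q}dx,\qquad \cM_0:=\{u\in X:\|D^su\|_p\le1\},\qquad
\beta^*:=\frac1{|B_1|}\left(\frac{\pi^{n/2}2^s\,\Gamma(\frac{s+i}2)}{\Gamma(\frac{n-s+i}2)}\right)^{q}.$$
In the classical setting $s=m$ is an integer, $i$ has the parity of $m$, and $X=W_0^{m,n/m}(\Omega)$. There Adams \cite{Adams}, extending the work of Moser \cite{Moser}, proved that
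\begin{equation}\label{Adams}
\sup_{\cM_0}J_\beta<+\infty\qquad\Longleftrightarrow\qquad\beta\le\beta^*.
\end{equation}
The inequality for the fractional Laplacian is due to Martinazzi \cite{Mar}.

At $\beta=\beta^*$ maximizing sequences might concentrate, and attainment of the supremum has been established in only a few cases. For $m=1$ it was proved by Carleson and Chang \cite{CC} on balls, and by Flucher \cite{Flu} and Lin \cite{Lin} on bounded domains. For $n=2m$ and smooth bounded $\Omega$ it was proved by Lu and Yang \cite{LY} when $m=2$, and by DelaTorre and Mancini \cite{DM} for all $m$. In the same setting, Chen and Deng \cite{CD} recently found the exact concentration level and proved compactness of maximizing sequences. Mancini and Martinazzi \cite{MM} treated $n=1$, $s=\frac12$ on intervals. There are also partial results for related problems: de Oliveira and Macedo \cite{OM} consider Navier conditions on balls for $m=2$ and large $n$, and Le and Wei \cite{LW} consider the Gagliardo seminorm. To our knowledge, no case of \eqref{Adams} with $m\ge2$ and $n\ne2m$ has been settled, even on a ball. We settle all of them.

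\begin{trm}\label{first}
For all integers $1\le m<n$ and every nonempty open set $\Omega\subseteq\R^n$ of finite measure, the supremum in Adams' inequality \eqref{Adams} on $W^{m,n/m}_0(\Omega)$ is attained at $\beta=\beta^*$.
\end{trm}

This is a special case of a result on improved inequalities of any real order. For $\alpha\in\R$, let
$$\lambda_1(\Omega):=\inf_{u\in X\setminus\{0\}}\frac{\|D^su\|_p^p}{\|u\|_p^p},\qquad
\cM_\alpha:=\{u\in X:\|D^su\|_p^p-\alpha\|u\|_p^p\le1\},\qquad S_{\alpha,\beta}:=\sup_{\cM_\alpha}J_\beta .$$
Constraints of this kind go back to Tintarev \cite{Tin}. For $0\le\alpha<\lambda_1(\Omega)$ and smooth bounded $\Omega$, extremals were found in \cite{Yang,Ngu1} for $m=1$, in \cite{Ngu2} for $n=2m=4$, and in \cite[Theorem 1.2]{DM} for $n=2m$. See \cite{CWZ} for improved fractional inequalities on intervals.

\begin{trm}\label{main}
Let $n\ge1$ and $0<s<n$, and let $\Omega\subseteq\R^n$ be a nonempty open set of finite measure. For both choices of $D^s$ and both choices of $X$:
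\begin{enumerate}
\item If $-\infty<\alpha<\lambda_1(\Omega)$ and $0<\beta\le\beta^*$, then $S_{\alpha,\beta}$ is finite and attained. Moreover, every maximizing sequence has a subsequence converging strongly in $X$ to an extremal.
\item If $\beta>\beta^*$, or if $\beta>0$ and $\alpha\ge\lambda_1(\Omega)$, then $S_{\alpha,\beta}=+\infty$.
\end{enumerate}
\end{trm}

Thus the main theorem of \cite{DM} holds without the assumptions that $p=2$, that the order is an integer, that $\Omega$ is smooth and bounded, and that $\alpha\ge0$. In particular we answer the question raised in \cite{DM} about odd dimensions and fractional orders. As in \cite{MM,MMS}, the nonlocal energy is computed on all of $\R^n$. We do not address the variant of \cite{Mar} in which it is computed on $\Omega$ only, nor Navier boundary conditions.

As in \cite{CC,DM}, we bound the functional along concentrating sequences and then exceed the bound with a test function. In our generality, however, there is no classification of bubbles, no expansion of Green's function, and no way to exclude blow-up at the boundary. Three ideas replace these tools.

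First, we use no Euler--Lagrange equation. The remainder in Young's inequality shows that a concentrating sequence has an outer profile $G$ and an inner profile $V$, each with finite remainder. Its limiting value is at most a number $|\Omega|+\Theta(G,V)$ (Proposition \ref{big}). We never identify $G$, $V$ or $\Theta$. The estimate behind this step, Lemma \ref{two}, is a spatial version of the one-dimensional lemma of Adams \cite{Adams}. Stability in H\"older's inequality plays a similar role in the one-dimensional work of Li and Sun \cite{LS}.

Secondly, we glue these same profiles so that the bubble has volume of order $e^{-L}$. Strict convexity of $|u|^q$ yields a gain $c/L$. For $n=2m$, this gain is the centered second moment which appears in the expansions of \cite{CD}. The cost of the gluing is integrable in $L$, so it is $o(1/L)$ along a sequence.

Finally, the complement of $\Omega$ may accumulate at the blow-up point. To respect the boundary condition, we take a smooth minimum of the two profiles. This adds energy at some levels of $G$ and removes it at higher ones, and on average in $L$ the balance is favorable. The nonlocal errors are controlled by a pointwise chain rule, in the spirit of Hedberg \cite{Hed} and of Maz'ya and Shaposhnikova \cite{MS}.

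Section \ref{prel} collects notation and basic tools. In Section \ref{ineq} we prove that $S_{\alpha,\beta^*}$ is finite, and in Section \ref{blow} we extract the profiles. Section \ref{test} contains the test functions and the proof of Theorem \ref{main}. Two estimates for $D^s$ are proved in the Appendix.

\section{Preliminaries}\label{prel}
We normalize by setting
$$A:=(\beta^*)^{-1/q}D^s,\qquad \bar\alpha:=(\beta^*)^{-p/q}\alpha,\qquad\bar\lambda:=(\beta^*)^{-p/q}\lambda_1(\Omega),\qquad E(u):=\|Au\|_p^p-\bar\alpha\|u\|_p^p.$$
Then $S_{\alpha,\beta}$ is the supremum of $\int_\Omega e^{(\beta/\beta^*)|u|^q}dx$ over $u\in X$ with $E(u)\le1$. Recall that $H^{s,p}(\R^n)=\{u\in L^p:Au\in L^p\}$, with equivalent norms. The space $X$ is weakly closed and stable under multiplication by $C_c^\infty(\R^n)$. Integrals without a domain are over $\R^n$. We denote by $M$ the Hardy--Littlewood maximal operator and by $[f]$ the norm of $f$ in weak $L^p$.

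For $u\in C_c^\infty(\R^n)$ the Riesz representation formula reads $u(x)=\int K(y-x)\cdot Au(y)\,dy$, where
$$K(y)=|B_1|^{-1/q}|y|^{s-n}\quad(i=0),\qquad K(y)=-|B_1|^{-1/q}|y|^{s-n}\frac y{|y|}\quad(i=1).$$
We put
$$a:=|K|^{q-2}K,\qquad d\nu:=|K|^qdx=|K||a|\,dx=\frac{dx}{|B_1||x|^n},\qquad U(x):=n\log\frac1{|x|}.$$
Note that $|a|$ is a multiple of $|x|^{-s}$, and that $Ma\le C|a|$.

Fix a radial $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and let $\chi_r:=\chi(\cdot/r)$. Let $\zeta_r$ be a standard nonnegative mollifier supported in $B_r$. If $A^*$ is the formal adjoint of $A$, the radial function
$$\rho:=A^*((1-\chi)K)=\delta_0-A^*(\chi K)$$
is smooth, by the first expression. By the second, $\int\rho=1$ and $|\nabla^j\rho|\le C_j(1+|x|)^{-n-s}$. Define
$$\rho_r:=r^{-n}\rho(\cdot/r),\qquad P_ru:=\rho_r*u,\qquad I_rf(x):=\int(\chi_rK)(y-x)\cdot f(y)\,dy.$$
Let $\cC$ be the class of $u\in L^1_{loc}(\R^n)$ such that $\fint_{B_R}|u|=O(\log R)$ as $R\to\infty$ and the distribution $Au$ lies in weak $L^p$. By duality, every $u\in\cC$ satisfies
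\begin{equation}\label{rep}
u=P_ru+I_rAu\qquad\text{for all }r>0.
\end{equation}

\begin{lemma}\label{basic}
Let $u\in\cC$, $f=Au$ and $[f]\le\Lambda$. Put $\omega(x,r):=r^{s-n}\int_{B_r(x)}|f|$ and $\delta:=r^sMf(x)$. Then, for $r\le R\le2r$, $1\le\gamma<q$ and $j\ge1$,
\begin{equation}\label{lin}
\begin{gathered}
|P_ru(x)-P_Ru(x)|+\Big(\fint_{B_r(x)}|I_rf|^\gamma\Big)^{1/\gamma}\le C\omega(x,4r),\\
r^j\sup_{B_r(x)}|\nabla^jP_ru|\le C\sum_{l\ge0}2^{-lj}\omega(x,2^lr).
\end{gathered}
\end{equation}
Moreover, with constants depending also on $\Lambda$:
\begin{enumerate}
\item $\omega(x,r)\le C\min(1,\delta)$ and $|I_rf(x)|\le C\log(1+\delta)$.
\item $r^j|\nabla^jP_ru|\le C\min(1,\delta)^{\min(1,j/n)}$ in $B_r(x)$.
\item $\fint_{B_r(x)}e^{c|u-P_ru(x)|}\le C$, and $\fint_{B_r(x)}|u-u(x)|\le C\delta^{1/n}$ for a.e.\ $x$.
\item If $|f|\le\Lambda r^{-s}+h$ in $B_{3r}(x)$ with $\|h\|_p\le\Lambda$, then $\fint_{B_r(x)}e^{c|u-P_ru(x)|^q}\le C$.
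\end{enumerate}
\end{lemma}
\begin{proof}
We have $P_ru-P_Ru=(I_R-I_r)f$. Together with $\chi K\in L^\gamma$, this gives the first line of \eqref{lin}. For the second, differentiate the same identity and let $R\to\infty$, noting that $\nabla^jP_Ru=O(R^{-j}\log R)$ locally.

The bound on $\omega$ is immediate, and $|I_rf(x)|\le C\sum_{l\ge0}\min(1,2^{-ls}\delta)$ completes the proof of \emph{1}. With $\vartheta=\min(1,j/n)$, we have $\omega(x,2^lr)\le C(2^{ls}\min(1,\delta))^\vartheta$ and $s\vartheta<j$. This gives \emph{2}.

In $B_r(x)$ we now have $|u-P_ru(x)|\le C+C\log(1+r^sMf)$. Also $\fint_{B_r(x)}r^sMf\le C$, because $[Mf]\le C$. This proves the first part of \emph{3}. The second part follows from it and \emph{1} if $\delta\ge1$, and from \eqref{lin}, \emph{1} and \emph{2} if $\delta\le1$.

For \emph{4}, take $y\in B_r(x)$ and split $I_rf(y)$ at distance $(r^{-s}+Mh(y))^{-1/s}$ from $y$, as in \cite{Hed}. Using H\"older's inequality on the outer part, we get $|I_rf(y)|^q\le C\log(2+r^sMh(y))$, and we conclude as before.
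\end{proof}

The next two lemmas are proved in the Appendix.

\begin{lemma}\label{chain}
Let $u\in\cC$ with $[Au]\le\Lambda$, let $\lambda\ge1$, and let $T\in C^\infty(\R)$ satisfy $|T^{(j)}|\le\Lambda\lambda^{1-j}$ for $1\le j\le2n$. Then $T(u)\in\cC$ and
$$AT(u)=T'(u)Au+\cR,\qquad|\cR|\le C\lambda^{-1}M(Au).$$
If $T$ is affine on $(-\infty,\lambda]$, then $|\cR|\le C\lambda^{-1}e^{-c(\lambda-u)_+}M(Au)$. The constants depend only on $n,s,\Lambda$.
\end{lemma}

Set $\theta:=\frac12\min(1,s,n-s)$, $\varpi_r(x):=\min(|x|/r,r/|x|)^\theta$ and $\Sigma_r:=\{r/2\le|x|\le3r\}$.

\begin{lemma}\label{cut}
Let $u\in\cC$, $f=Au$, $r>0$ and $\sigma:=|P_ru(0)|+\int\varpi_r|K||f|\,dx$. Then, with $C=C(n,s)$,
$$|A(\chi_ru)-\chi_rf|(x)\le\frac{C\sigma r^n}{(r+|x|)^{n+s}}+C1_{\Sigma_r}(x)\int_{\Sigma_r}\frac{|f(z)|\,dz}{r^{1/2}|x-z|^{n-1/2}}.$$
In particular, $\|A(\chi_ru)\|_p\le C(\|f\|_{L^p(B_{3r})}+[f]+|P_ru(0)|)$.
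\end{lemma}

The boundary condition enters our arguments through the following two statements.

\begin{lemma}\label{member}
\begin{enumerate}
\item Let $z\in X$ and $\xi,y\in C_c^\infty(\R^n)$, and let $T$ be as in Lemma \ref{chain}. If $\xi\, T(y)\equiv0$, then $\xi\,T(y-z)\in X$.
\item If $z\in H^{s,p}(\R^n)$ and $\xi z\in X$ for all $\xi\in C_c^\infty(\R^n\setminus\{x_0\})$, then $z\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{1.} By Lemma \ref{chain}, the map $z\mapsto\xi\,T(y-z)$ is bounded on bounded subsets of $H^{s,p}$. It is continuous in $L^p$, and $\xi\,T(y-z)$ vanishes wherever $z$ does. This settles the case $X=\tilde H^{s,p}(\Omega)$. The map also preserves $C_c^\infty(\Omega)$, so the other case follows by weak closure.

\emph{2.} Let $x_0=0$. If $z$ is bounded, the functions $(\chi_{1/r}-\chi_r)z\in X$ are bounded in $H^{s,p}$ by Lemma \ref{cut}. They tend to $z$ in $L^p$ as $r\to0$, so $z\in X$. In general, by \emph{1}, this argument applies to $\lambda\arctan(z/\lambda)$. These functions are bounded in $H^{s,p}$ by Lemma \ref{chain}, and they tend to $z$ in $L^p$ as $\lambda\to\infty$.
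\end{proof}

\begin{lemma}\label{compact}
Let $v_k\in X$ and $x_k\in\R^n$ satisfy $|Av_k|\le C|x-x_k|^{-s}1_{B_2(x_k)}+h_k$ and $\|v_k\|_p+\|h_k\|_p\le C$. Then a subsequence of $v_k$ converges in $L^p$ and a.e.\ to some $G\in\cC$. Moreover, there is $x_0\in\R^n$ such that $\xi G\in X$ for all $\xi\in C_c^\infty(\R^n\setminus\{x_0\})$. If $x_k$ converges, we can take $x_0=\lim x_k$.
\end{lemma}
\begin{proof}
By \eqref{rep} with $r=1$ and Young's convolution inequality, $v_k$ is bounded in $L^{2p}$. For fixed $r$ the functions $P_rv_k$ are bounded in $C^1$, while $I_rAv_k\to0$ in $L^1_{loc}$ as $r\to0$, uniformly in $k$. Hence a subsequence converges a.e., and also in $L^p$ because $|\Omega|<\infty$. Since $[Av_k]\le C$, the limit lies in $\cC$.

We may assume that $x_k\to x_0$ or $|x_k|\to\infty$; in the latter case take any $x_0$. For $x\ne x_0$ and small $r$, the sequence $\chi_r(\cdot-x)v_k$ is bounded in $X$ by Lemma \ref{cut}. Thus $\chi_r(\cdot-x)G\in X$, and a partition of unity ends the proof.
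\end{proof}

In particular $X$ embeds compactly in $L^p$. For $u\in X$ we have $\|P_ru\|_{L^p(\Omega)}\le Cr^{-n}|\Omega|\|u\|_p$, so \eqref{rep} with $r$ large gives $\|u\|_p\le C\|Au\|_p$. Therefore $\lambda_1(\Omega)$ is positive and attained.

Finally, consider the remainder in Young's inequality,
$$\cD(f,F):=(q-1)|f|^p-qF\cdot f+|F|^q\ge0 .$$
It is convex in $f$, and
\begin{gather}
|f|^p\le C(\cD(f,F)+|F|^q),\qquad|F|^q\le C(\cD(f,F)+|f|^p),\label{D1}\\
\cD(f,F)\ge(q-1-q\kappa^{1-p})|f|^p\qquad\text{if }|f|\ge\kappa|F|^{q-1},\ \kappa>0.\label{D2}
\end{gather}
Since $\cD(f,K)/(q-1)$ is the first order Taylor remainder of $|f|^p$ at $a$, we also have the standard bounds
\begin{equation}\label{D3}
\cD(f,K)\simeq|K|^q\,\Phi\Big(\frac{|f-a|}{|a|}\Big),\qquad|\nabla_f\cD(f,K)|\le C|K|\,\Psi\Big(\frac{|f-a|}{|a|}\Big),
\end{equation}
where $\Psi(b):=(1+b)^{p-2}b$ and $\Phi(b):=b\Psi(b)$. Both functions are increasing and doubling, $\Phi$ is comparable to a convex function, and
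\begin{equation}\label{D4}
b+\Psi(b)\le C\big(\Phi(b)^{1/2}+\Phi(b)\big).
\end{equation}

\section{The improved inequality}\label{ineq}
From now on, until the proof of part \emph{2} of Theorem \ref{main}, we assume $\bar\alpha<\bar\lambda$. For $t\ge n$ let
$$r_t:=e^{-t/n},\qquad F_t:=(\chi-\chi_{r_t})K,\qquad F_{x,t}:=F_t(\cdot-x).$$
Then $|F_t(y)|\le C(r_t+|y|)^{s-n}1_{B_2}(y)$ and $\int F_t\cdot a=t$. Moreover $\|F_t\|_q^q=t+c_0$, with $c_0$ independent of $t$. By \eqref{rep},
\begin{equation}\label{mean}
P_{r_t}v(x)-P_1v(x)=\int F_{x,t}\cdot Av .
\end{equation}
Hence every $v\in X$ satisfies the identity
\begin{equation}\label{key}
qP_{r_t}v(x)-(q-1)E(v)=t+c_0-\cB_{x,t}(v),
\end{equation}
where
$$\cB_{x,t}(v):=\int\cD(Av,F_{x,t})-(q-1)\bar\alpha\|v\|_p^p-qP_1v(x).$$

\begin{lemma}\label{coercive}
There are $c,C>0$ such that, for all $v\in X$, $x\in\R^n$ and $t\ge n$,
$$\cB_{x,t}(v)\ge c\Big(\int\cD(Av,F_{x,t})+\|v\|_p^p\Big)-C.$$
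\end{lemma}
\begin{proof}
Fix $\alpha'$ with $\max(\bar\alpha,0)<\alpha'<\bar\lambda$. Since $|P_1v|\le C\|v\|_p$, it suffices to prove that
$$(q-1)\alpha'\|v\|_p^p\le\int\cD(Av,F_{x,t})+C.$$
If this fails, there are $v_k,x_k,t_k$ with $N_k:=\|v_k\|_p\to\infty$ and $\int\cD(Av_k,F_{x_k,t_k})\le(q-1)\alpha'N_k^p$. Put $z_k=v_k/N_k$. Let $h_k$ equal $Az_k$ where $|Av_k|\ge N_k^{1/2}|F_{x_k,t_k}|^{q-1}$, and zero elsewhere. By \eqref{D2},
$$\|h_k\|_p^p\le\alpha'+o(1),\qquad|Az_k-h_k|\le CN_k^{-1/2}|x-x_k|^{-s}1_{B_2(x_k)}.$$
By Lemma \ref{compact}, a subsequence of $z_k$ converges in $L^p$ to some $z$ with $\|z\|_p=1$. As $Az_k-h_k\to0$ in $L^1$, we get $\|Az\|_p^p\le\alpha'$. Lemmas \ref{compact} and \ref{member} give $z\in X$, which contradicts $\alpha'<\bar\lambda$.
\end{proof}

For the rest of this section let $u\in X$ with $E(u)\le1$, so that $\|u\|_p+\|Au\|_p\le C$. No constant will depend on $u$. Define
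$$N(x,t):=|P_{r_t}u(x)|^q,\qquad d(x,t):=t-N(x,t),\qquad v_{x,t}:=\pm N(x,t)^{1/p}u,$$
with the sign chosen so that $P_{r_t}v_{x,t}(x)=N(x,t)$. Since $E(v_{x,t})\le N(x,t)$, \eqref{key} gives
\begin{equation}\label{deficit}
\cB_{x,t}(v_{x,t})\le d(x,t)+c_0 .
\end{equation}
By Lemma \ref{coercive}, $d(x,t)\ge-C$. If $d(x,t)\le j$ with $j\ge1$, the same lemma and \eqref{D1} show that $v=v_{x,t}$ satisfies
\begin{equation}\label{struct}
\int\cD(Av,F_{x,t})+\|v\|_p^p\le Cj,\qquad|Av|\le C|F_{x,t}|^{q-1}+h,\qquad\|h\|_p^p\le Cj.
\end{equation}
The next lemma says that $d$ can be small near only one point and one scale.

\begin{lemma}\label{two}
There is $\kappa\ge2n$ with the following property. If $j\ge1$, $t,t'\ge\kappa j$, $d(x,t)\le j$ and $d(x',t')\le j$, then $|t-t'|\le Cj$ and $|x-x'|\le e^{Cj}r_t$.
\end{lemma}
\begin{proof}
We may assume $t\le t'$. Write $v,v'$ and $F,F'$ for the functions attached to the two pairs. We have $t/2\le N(x,t)\le Ct$, and likewise for $(x',t')$. The Hardy--Littlewood rearrangement inequality gives
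$$\int|F'||F|^{q-1}\le C\int_{B_2}|y|^{s-n}(r_t+|y|)^{-s}dy\le Ct.$$
Therefore, by \eqref{mean} and \eqref{struct},
$$(t'/2)^{1/q}\le C+Ct^{-1/p}\int|F'||Av|\le Ct^{1/q}+C\kappa^{-1/p}(t')^{1/q}.$$
For large $\kappa$ we obtain $t'\le Ct$, with $C$ independent of $\kappa$. Thus $|Av'|\le C|Av|$, and \eqref{D1} yields
$$|F'|^q\le C_0\big(\cD(Av',F')+\cD(Av,F)+|F|^q\big).$$
Let $\ell=\min(1,|x-x'|+r_t)$. If $c$ is small, on the set $\{2r_{t'}<|y-x'|<c\ell\}$ we have $|F'|^q=|K(y-x')|^q\ge2C_0|F|^q$. Integrating over this set and using \eqref{struct}, we find $\ell\le e^{Cj}r_{t'}$. For large $\kappa$ the right-hand side is less than $1$. Hence $|x-x'|+r_t\le e^{Cj}r_{t'}$, which gives both claims.
\end{proof}

For a.e.\ $x$, let $\tau(x)$ be the least $\tau\ge n$ such that $M(Au)(x)^p\le e^\tau/\tau$, and put $d(x):=d(x,\tau(x))$.

\begin{prop}\label{tail}
We have $e^{|u|^q}\le Ce^{\tau-d}\le Ce^\tau$ a.e., and
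\begin{equation}\label{tails}
\int_{\{\tau>n,\ d>j\}}e^{|u|^q}dx\le Cje^{-j}\qquad\text{for all }j\ge1.
\end{equation}
Moreover, $S_{\alpha,\beta^*}<+\infty$.
\end{prop}
\begin{proof}
By Lemma \ref{basic}, $|u(x)-P_{r_\tau}u(x)|\le Cr_\tau^sM(Au)(x)\le C\tau^{-1/p}$. Since $|P_{r_\tau}u(x)|\le C\tau^{1/q}$, it follows that $|u(x)|^q\le\tau-d+C$. This is the first assertion.

The other two follow by summing over the sets $\{l<d\le l+1\}$, once we prove that
\begin{equation}\label{count}
\int_{\{\tau>n,\ d\le j\}}e^\tau dx\le Cj .
\end{equation}
On $\{\tau>n\}$ we have $e^\tau=\tau M(Au)^p$. So the part where $\tau\le\kappa j$ contributes at most $Cj$, by the maximal theorem. If the remaining part is not empty, choose a point $x_0$ in it, and let $t_0=\tau(x_0)$ and $v=v_{x_0,t_0}$. By Lemma \ref{two}, this part lies in the ball of center $x_0$ and radius $e^{Cj}r_{t_0}$, and $\tau\le Ct_0$ on it. There, by \eqref{struct},
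$$e^\tau\le CM(Av)^p\le C(r_{t_0}+|x-x_0|)^{-n}+C(Mh)^p .$$
Integration over the ball gives \eqref{count}.
\end{proof}

\section{Blow-up analysis of bounded sequences}\label{blow}
We call $(G,V)$ a \emph{pair of profiles} if:
\begin{itemize}
\item $G\in\cC\cap L^p$, $\xi G\in X$ for all $\xi\in C_c^\infty(\R^n\setminus\{0\})$, and the measure $\mu:=\cD(AG,\chi K)\,dx$ is finite;
\item $V\in\cC$, $P_1V(0)=0$, and the measure $\mu':=\cD(AV,(1-\chi)K)\,dy$ is finite.
\end{itemize}
The origin is not required to lie in $\Omega$. To such a pair we associate the numbers
\begin{align*}
\cB(G,V)&:=\mu(\R^n)+\mu'(\R^n)-(q-1)\bar\alpha\|G\|_p^p-qP_1G(0),\\
\Theta(G,V)&:=e^{c_0-\cB(G,V)}\int e^{qV}dy.
\end{align*}

\begin{prop}\label{big}
Let $u_k\in X$ with $E(u_k)\le1$. Then either $e^{|u_k|^q}$ is uniformly integrable on $\Omega$, or, after passing to a subsequence and translating $\Omega$, there is a pair of profiles such that
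$$\limsup_{k\to\infty}\int_\Omega e^{|u_k|^q}dx\le|\Omega|+\Theta(G,V).$$
\end{prop}
\begin{proof}
Let $d_k$ and $\tau_k$ be the functions of Section \ref{ineq} for $u_k$. Suppose that for each $j$ there is $t_*\ge n$ such that, for large $k$, we have $d_k(x,t)>j$ for all $x$ and all $t\ge t_*$. By Proposition \ref{tail}, $e^{|u_k|^q}$ is then bounded on $\{\tau_k\le t_*\}$, and its integral over the complement is at most $Cje^{-j}$. This gives the first alternative.

Otherwise, along a subsequence, there are $x_k$ and $t_k\to\infty$ with $d_k(x_k,t_k)\le j_0$, for some fixed $j_0\ge1$. Let $N_k=t_k-d_k(x_k,t_k)$ and $v_k=\pm N_k^{1/p}u_k$ be as in Section \ref{ineq}. By \eqref{struct}, $v_k$ is bounded in $L^p$, so we may assume $u_k\to0$ a.e.

\emph{The outer profile.} By \eqref{struct} and Lemma \ref{compact}, we may assume that $v_k\to G$ in $L^p$. The functions $Av_k(x_k+\cdot)$ are bounded in $L^p(\R^n\setminus B_r)$ for each $r>0$, and $F_{t_k}=\chi K$ on that set for large $k$. If $|x_k|\to\infty$, these functions converge weakly to $0$. Lower semicontinuity then gives $\int\cD(0,\chi K)=\int|\chi K|^q<\infty$, which is false. So, after a translation, we may assume that $x_k\to0$. The weak limit is then $AG$, and $\xi G\in X$ for all $\xi\in C_c^\infty(\R^n\setminus\{0\})$.

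\emph{The inner profile.} Let $V_k(y):=v_k(x_k+r_{t_k}y)-N_k$. Then $P_1V_k(0)=0$ and $|AV_k|\le C(1+|y|)^{-s}+h_k$ with $\|h_k\|_p\le C$. Lemma \ref{basic} gives $\fint_{B_R}|V_k|\le C\log(1+R)$ for $R\ge1$. As in Lemma \ref{compact}, a subsequence converges a.e.\ and in $L^1((1+|y|)^{-n-s}dy)$ to some $V\in\cC$. We have $P_1V(0)=0$ and $AV_k\rightharpoonup AV$ in $L^p_{loc}$.

In the variable $y$, the field $F_{x_k,t_k}$ rescales to $(1-\chi)K$ on any fixed ball, for large $k$. Apply lower semicontinuity on the disjoint sets $\{|x-x_k|>r\}$ and $\{|y|<R\}$, and let $r\to0$ and $R\to\infty$. We find that $(G,V)$ is a pair of profiles and, by \eqref{deficit},
\begin{equation}\label{lsc}
\cB(G,V)\le\liminf_{k\to\infty}\cB_{x_k,t_k}(v_k)\le c_0+\liminf_{k\to\infty}\,(t_k-N_k).
\end{equation}

\emph{The value of the functional.} Fix $j\ge j_0$ and split $\Omega$ into three parts. By bounded convergence, $\{\tau_k\le\kappa j\}$ contributes at most $|\Omega|+o(1)$. By \eqref{tails}, $\{\tau_k>\kappa j,\ d_k>j\}$ contributes at most $Cje^{-j}$. By Lemma \ref{two} and Proposition \ref{tail}, for large $k$ the remaining part lies in $\{|y|\le e^{Cj}\}$, and on it $e^{|u_k|^q-t_k}\le Ce^{Cj}$. For a.e.\ $y$,
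$$|u_k(x_k+r_{t_k}y)|^q=N_k^{1-q}|N_k+V_k(y)|^q=N_k+qV(y)+o(1).$$
Since $dx=e^{-t_k}dy$, the reverse Fatou lemma and \eqref{lsc} bound the contribution of this part by $\Theta(G,V)+o(1)$. Now let $j\to\infty$.
\end{proof}

\section{Test functions and conclusion of the proof}\label{test}
This section is mostly devoted to the following statement.

\begin{prop}\label{strict}
Every pair of profiles satisfies $S_{\alpha,\beta^*}>|\Omega|+\Theta(G,V)$.
\end{prop}

Fix $T_0\in C^\infty(\R)$ with $T_0(z)=z$ for $z\le1$ and $T_0(z)=0$ for $z\ge2$. By \eqref{D1} there is $C_1\ge1$, depending only on $p$ and $T_0$, such that
\begin{equation}\label{C1}
\cD(g+\vartheta(w-g),F)\le C_1\big(\cD(g,K)+|K|^q+|w|^p\big)
\end{equation}
for all $g,w$, whenever $|\vartheta|\le\|T_0'\|_\infty$ and $|F|\le|K|$. We set
$$\eta:=\frac1{4(C_1+1)}\le\frac18 .$$
All other constants may depend on $\eta$ and on the fixed pair $(G,V)$. They never depend on the large parameter $L$.

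\subsection{Behavior of the profiles}
Write $g:=AG$. By \eqref{D1}, there are $h_G,h_V\in L^p$ with
\begin{equation}\label{size}
|g|\le C|x|^{-s}+h_G,\qquad|AV|\le C(1+|y|)^{-s}+h_V.
\end{equation}
By \eqref{D3}, \eqref{D4} and the Cauchy--Schwarz inequality, $\int|F_t||g-a|\le C\sqrt t$. So \eqref{mean} gives the first of the expansions
\begin{equation}\label{drift}
P_{e^{-t/n}}G(0)=t+O(1+\sqrt t),\qquad P_{e^{t/n}}V(0)=-t+O(1+\sqrt t),\qquad t\ge0,
\end{equation}
and the second is obtained in the same way. Lemma \ref{basic} then yields, for $0<|x|\le1$ and $y\in\R^n$, numbers $\bar G(x)$ and $\bar V(y)$ such that
\begin{align}
\fint_{B_{|x|/4}(x)}e^{c|G-\bar G(x)|^q}&\le C,&\bar G(x)&=U(x)+O\big(1+U(x)^{1/2}\big),\label{expG}\\
\fint_{B_{(1+|y|)/4}(y)}e^{c|V-\bar V(y)|^q}&\le C,&\bar V(y)&=-n\log^+|y|+O\big(1+(\log^+|y|)^{1/2}\big).\label{expV}
\end{align}
Each dyadic annulus is covered by a bounded number of such balls. Since $q>1$, we deduce that
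\begin{equation}\label{decay}
e^{qV}\in L^\gamma(\R^n)\ \text{ for }1\le\gamma<\infty,\qquad\int_{|y|>R}e^{qV}dy\le CR^{-c}.
\end{equation}
In particular $0<\Theta(G,V)<\infty$, and $V$ is not constant.

\begin{lemma}\label{moll}
As $L\to\infty$, the smooth function $V_L:=\zeta_{e^{-L}}*V$ has the following properties.
\begin{enumerate}
\item $V_L(y)=-n\log^+|y|+o(L)$, uniformly for $|y|\le e^{L/n}$.
\item $|AV_L|\le Ce^{sL}$, and $|AV_L|\le C(1+|y|)^{-s}+h_L$ with $\|h_L\|_p\le C$.
\item $\cD(AV_L,(1-\chi)K)\le\zeta_{e^{-L}}*\mu'$, up to a function of $L^1$ norm $O(e^{-L})$.
\item $P_1V_L(0)=O(e^{-L})$ and $\int e^{qV}|V_L-V|\,dy=O(e^{-cL})$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $|y|\le e^{L/n}$, Jensen's inequality and \eqref{expV} give $|V_L(y)-\bar V(y)|^q\le CL$. This proves \emph{1}. Property \emph{2} follows from \eqref{size}.

For \emph{3}, put $F=(1-\chi)K$. We use the convexity of $\cD$ in its first argument, \eqref{size}, and the bound
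$$|\cD(f,F(y))-\cD(f,F(y-z))|\le C|z|(1+|y|)^{s-n-1}\big(|f|+(1+|y|)^{-s}\big),\qquad|z|\le1.$$

Finally, by Lemma \ref{basic}, $P_1V$ is Lipschitz and $|V_L-V|\le Ce^{-sL/n}(1+M(AV))$. Since $M(AV)\in L^\infty+L^p$, \eqref{decay} gives \emph{4}.
\end{proof}

\subsection{Gluing the profiles}
Let
$$\eps:=e^{-L/n},\qquad r:=e^{-(1-\eta)L/n},\qquad\lambda:=\eta L,\qquad T(z):=\lambda T_0(z/\lambda).$$
Define
$$W:=V_L(\cdot/\eps)+c_L,\qquad w:=AW,\qquad\phi:=W-G,$$
where the constant $c_L$ is chosen so that $P_r\phi(0)=0$. Our test function is
\begin{equation}\label{defv}
v:=G+\chi_r\,T(\phi).
\end{equation}
Note that $\phi\in\cC$, $[A\phi]\le C$ and $|w|\le e^{CL}$. By \eqref{drift} and Lemma \ref{basic}, $c_L=L+o(L)$. Hence Lemma \ref{moll} gives
\begin{equation}\label{W}
W=\min(U,L)+o(L)\qquad\text{uniformly in }B_1.
\end{equation}
Inside $B_1$, the truncation $T$ acts only on the exceptional set
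$$Z:=\{x\in B_1:\ \phi>\tfrac12\lambda-\tfrac14(U-L)_+\}.$$
In particular, $v=W$ in $B_r\setminus Z$.

\begin{lemma}\label{small}
We have $|Z|\le C\nu(Z)\le Ce^{-cL^q}$. Moreover,
$$|P_r(T(\phi))(0)|+|P_\eps v(0)-c_L|+\|v-G\|_p=O(e^{-cL}).$$
\end{lemma}
\begin{proof}
By \eqref{W}, on $Z$ we have $U-G\ge\frac12\lambda+\frac34(U-L)_+-o(L)\ge c(L+U)$. By \eqref{expG}, the part of $Z$ in $\{2^{-l-1}\le|x|<2^{-l}\}$ has $\nu$-measure at most $Ce^{-c(L+l)^q}$. Summing over $l\ge0$ gives the first claim.

For $\eps\le R\le1$, Lemma \ref{basic} gives $\int|\rho_R|\phi^2\le CL^2$. We also have
$$\int_Z|\rho_R|\le C\nu(Z),\qquad\int_{|x|>R'}|\rho_R|\le C(R/R')^s.$$
The functions $T(\phi)-\phi$ and $v-W$ are bounded by $C|\phi|$, and they vanish in $B_1\setminus Z$ and $B_r\setminus Z$ respectively. By the Cauchy--Schwarz inequality, $P_r(T(\phi)-\phi)(0)$ and $P_\eps(v-W)(0)$ are $O(e^{-cL})$. This gives the first two bounds, since $P_r\phi(0)=0$ and $P_\eps W(0)=c_L+O(e^{-L})$. Finally, $\|v-G\|_p\le C\|\phi\|_{L^p(B_{2r})}\le Cr^s$ by Lemma \ref{basic}.
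\end{proof}

\subsection{The energy of the test function}
The errors will be expressed through
\begin{gather*}
Q(L):=\int\varpi_r\,d\mu+\int\varpi_{r/\eps}\,d\mu',\qquad\mathfrak m(L):=\mu(\{\min(G,U)\ge L\}),\\
H(L):=C_1\big(\mathfrak m((1-4\eta)L)-\mathfrak m(L)\big)-\mathfrak m(L).
\end{gather*}
The term $Q$ accounts for the cutoff $\chi_r$, and $H$ for the truncation $T$.

\begin{lemma}\label{energy}
For large $L$ we have $v\in X$, and
$$\cB_{0,L}(v)\le\cB(G,V)+H(L)+CQ(L)+o(1/L).$$
\end{lemma}
\begin{proof}
Let $\cR$ be the remainder of Lemma \ref{chain} for $T(\phi)$. We write $Av=f_0+\chi_r\cR+\cK$, where
$$f_0:=g+\chi_rT'(\phi)(w-g),\qquad\cK:=A(\chi_rT(\phi))-\chi_rAT(\phi).$$
Set
$$\Pi:=|a|+Mg+Mw,\qquad b:=\frac{|g-a|+|w-a|+\Pi/L}{|a|},\qquad\tilde Q:=\int\varpi_r\Phi(b)\,d\nu .$$
Then
\begin{equation}\label{byb}
|f_0-a|+|\cR|+|AT(\phi)|\le Cb|a|.
\end{equation}

\emph{Step 1: a bound for $\tilde Q$.} By \eqref{size} and Lemma \ref{moll}, the integral of $\Pi^p$ over any dyadic annulus is bounded. So on any such annulus $\int\Phi(b)\,d\nu\le C$ and $\int\Phi(\Pi/(L|a|))\,d\nu\le CL^{-\min(p,2)}$. In particular $\tilde Q\le C$. Furthermore,
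\begin{equation}\label{ends}
\int_{\{|x|\le2\eps\}\cup\{|x|\ge1\}}\varpi_r\,d\nu=O(e^{-cL}).
\end{equation}
For $2\eps\le|x|\le1$ we have $\chi K=(1-\chi_\eps)K=K$. There we apply \eqref{D3} to $g$ and $w$, and use Lemma \ref{moll}\,\emph{3} together with the H\"older continuity of $\varpi_1$. We obtain
\begin{equation}\label{Qtilde}
\tilde Q\le CQ(L)+o(1/L).
\end{equation}

\emph{Step 2: the term $f_0$.} We integrate $\cD(f_0,F_L)$ over five regions.
\begin{itemize}
\item Outside $B_{2r}$ we have $f_0=g$ and $F_L=\chi K$. The contribution is $\mu(\R^n\setminus B_{2r})$.
\item On $B_{2r}\setminus B_r$ the contribution is at most $C\tilde Q$, by \eqref{D3} and \eqref{byb}.
\item On $Y_1:=B_r\cap\{\phi\le\lambda\}$ we have $f_0=w$ and $F_L=(1-\chi_\eps)K$. By scaling and Lemma \ref{moll}, the contribution is at most $\mu'(\R^n)+O(e^{-L})$.
\item On $Y_2:=B_r\cap\{\lambda<\phi<2\lambda\}\subseteq Z$ we use \eqref{C1}, the bound $|w|\le e^{CL}$ and Lemma \ref{small}. Since $q>1$, the contribution is at most $C_1\mu(Y_2)+O(e^{-L})$.
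\item On $Y_3:=B_r\cap\{\phi\ge2\lambda\}\subseteq Z$ we have $f_0=g$ and $\cD(g,F_L)\le\cD(g,K)+q|K||g|$. By \eqref{size}, $\int_Z|K||g|\le C\nu(Z)^{1/q}$. The contribution is at most $\mu(Y_3)+O(e^{-L})$.
\end{itemize}
In $B_r$ we have $U\ge(1-\eta)L$. Thus \eqref{W} implies, for large $L$,
$$\{\min(G,U)\ge L\}\subseteq Y_1,\qquad Y_2\subseteq\{(1-4\eta)L\le\min(G,U)<L\}.$$
Hence $C_1\mu(Y_2)-\mu(Y_1)\le H(L)$. Adding the five contributions, we get
\begin{equation}\label{f0}
\int\cD(f_0,F_L)\le\mu(\R^n)+\mu'(\R^n)+H(L)+C\tilde Q+O(e^{-L}).
\end{equation}

\emph{Step 3: the term $\cR$.} Put $f_1:=f_0+\chi_r\cR$. By Lemma \ref{chain},
$$\int|\cD(f_1,F_L)-\cD(f_0,F_L)|\le C\int_{B_1}\Pi^{p-1}|\cR|\le\frac CL\int_{B_1}\Pi^pe^{-c(\lambda-\phi)_+}.$$
In $B_1\setminus Z$ we have $\lambda-\phi\ge\frac12\lambda+\frac14(U-L)_+$. Summing over dyadic annuli, this set contributes $O(e^{-cL})$ to the last integral. On $Z$ we use $\Pi\le C|a|+Mh_G+e^{CL}$. Since $Mh_G$ is a fixed function in $L^p$, Lemma \ref{small} gives $\int_Z\Pi^p\to0$. Therefore
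\begin{equation}\label{f1}
\int\cD(f_1,F_L)\le\int\cD(f_0,F_L)+o(1/L).
\end{equation}

\emph{Step 4: the term $\cK$.} By \eqref{D4}, the Cauchy--Schwarz inequality and the bound $\tilde Q\le C$,
$$\int\varpi_r\,(b+\Psi(b))\,d\nu\le C\tilde Q^{1/2}.$$
Apply Lemma \ref{cut} to $T(\phi)$, using \eqref{byb} and Lemma \ref{small}. We find
$$|\cK|\le(C\sigma\varpi_r+b')|a|,\qquad\sigma\le C\tilde Q^{1/2}+O(e^{-cL})\le C,$$
where $b'$ comes from the second term in that lemma and is supported in $\Sigma_r$. The kernel of that term is integrable, so Jensen's inequality gives
$$\int\Phi(b')\,d\nu\le C\int_{\Sigma_r}\Phi(b)\,d\nu\le C\tilde Q.$$
From \eqref{D3}, \eqref{byb} and the inequality $\Psi(b)b'\le\Phi(b)+\Phi(b')$, we obtain
\begin{align*}
\int|\cD(f_1+\cK,K)-\cD(f_1,K)|&\le C\int\big(\sigma\varpi_r\Psi(b)+\sigma^2\varpi_r^2\big)d\nu+C\int_{\Sigma_r}\big(\Phi(b)+\Phi(b')\big)d\nu\\
&\le C\tilde Q+O(e^{-cL}).
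\end{align*}
Replacing $K$ by $F_L$ changes the difference on the left by $q(K-F_L)\cdot\cK$. This has $L^1$ norm $O(e^{-cL})$ by \eqref{ends}. Together with \eqref{Qtilde}, \eqref{f0} and \eqref{f1}, this proves
\begin{equation}\label{total}
\int\cD(Av,F_L)\le\mu(\R^n)+\mu'(\R^n)+H(L)+CQ(L)+o(1/L).
\end{equation}

\emph{Step 5: the boundary condition.} By \eqref{total} and \eqref{D1}, $v\in H^{s,p}(\R^n)$. By \eqref{W}, $W>2\lambda$ in $B_{2r}$, so $\chi_rT(W)\equiv0$. Given $\xi\in C_c^\infty(\R^n\setminus\{0\})$, take $\xi'$ in the same space with $\xi'=1$ on the support of $\xi$. Then
$$\xi v=\xi G+\xi\chi_r\,T(\xi'W-\xi'G)\in X$$
by part \emph{1} of Lemma \ref{member}, and part \emph{2} gives $v\in X$.

Finally, the lower order terms of $\cB_{0,L}(v)$ and $\cB(G,V)$ differ by $O(e^{-cL})$, because $\|v-G\|_p=O(e^{-cL})$. So the stated estimate follows from \eqref{total}.
\end{proof}

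\subsection{Choice of the scale}
\begin{proof}[Proof of Proposition \ref{strict}]
The integrals of $\varpi_r(x)$ and $\varpi_{r/\eps}(y)$ with respect to $L$ are bounded independently of $x$ and $y$. Hence $\int_0^\infty Q\,dL<\infty$. Moreover, for every $L_1>0$, our choice of $\eta$ gives
$$\int_0^{L_1}H\,dL\le\Big(\frac{C_1}{1-4\eta}-C_1-1\Big)\int_0^{L_1}\mathfrak m\,dL=0.$$
Since $1/L$ is not integrable at infinity, $\liminf_{L\to\infty}L\,(H(L)+CQ(L))\le0$. By Lemma \ref{energy}, there is a sequence $L\to\infty$ along which
\begin{equation}\label{goodL}
\cB_{0,L}(v)\le\cB(G,V)+o(1/L).
\end{equation}
We work along this sequence. Then $\cB_{0,L}(v)$ is bounded, by Lemma \ref{coercive}, and $P_\eps v(0)=L+o(L)$. So \eqref{key} shows that $E_L:=E(v)=L+o(L)$.

Let $u:=E_L^{-1/p}v$, so that $E(u)=1$. Apply the inequality $|z|^q\ge qz-(q-1)+c\min(1,(z-1)^2)$ with $z=v/E_L$. It gives
$$|u|^q\ge qv-(q-1)E_L+\frac cL\min\big(1,(v-E_L)^2\big).$$
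Let $Y:=\eps^{-1}(B_r\setminus Z)$. For $y\in Y$ we have $v(\eps y)=V_L(y)+c_L$. By \eqref{key}, Lemma \ref{small} and \eqref{goodL},
$$qv(\eps y)-(q-1)E_L\ge qV_L(y)+L+c_0-\cB(G,V)-o(1/L).$$
Since $v=W>0$ in $B_r\setminus Z$, this set is contained in $\Omega$ up to a null set. Writing $z_L:=E_L-c_L$, we obtain
$$\int_\Omega e^{|u|^q}dx\ge|\Omega|-|B_r|+e^{c_0-\cB(G,V)-o(1/L)}\int_Ye^{qV_L}\Big(1+\frac cL\min\big(1,(V_L-z_L)^2\big)\Big)dy.$$
The complement of $Y$ consists of $\{|y|\ge e^{\eta L/n}\}$ and a set of measure $O(e^{-L})$. Using $e^{qV_L}\ge e^{qV}(1+q(V_L-V))$, \eqref{decay} and Lemma \ref{moll}, we get
$$\int_Ye^{qV_L}dy\ge\int e^{qV}dy-O(e^{-cL}).$$
Along a subsequence, $z_L\to z_\infty\in[-\infty,\infty]$, while $V_L\to V$ and $1_Y\to1$ a.e. Since $V$ is not constant, Fatou's lemma gives
$$\liminf_{L\to\infty}\int_Ye^{qV_L}\min\big(1,(V_L-z_L)^2\big)dy\ge\int e^{qV}\min\big(1,(V-z_\infty)^2\big)dy>0.$$
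Therefore $S_{\alpha,\beta^*}\ge|\Omega|+\Theta(G,V)+c/L-o(1/L)$ for some $c>0$, and the claim follows by taking $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{1.} Finiteness was proved in Proposition \ref{tail}. Let $u_k$, with $E(u_k)\le1$, be a maximizing sequence. We claim that $e^{(\beta/\beta^*)|u_k|^q}$ is uniformly integrable on $\Omega$. If $\beta<\beta^*$, this follows from $S_{\alpha,\beta^*}<\infty$. If $\beta=\beta^*$, it follows from Proposition \ref{big}, whose second alternative is excluded by Proposition \ref{strict}.

A subsequence of $u_k$ converges to some $u_0$ weakly in $X$, in $L^p$ and a.e. Then $E(u_0)\le1$, and by Vitali's theorem $u_0$ is an extremal. Since $S_{\alpha,\beta}>|\Omega|$, we have $u_0\ne0$, and maximality forces $E(u_0)=1$. Hence $\|Au_k\|_p\to\|Au_0\|_p$, and the convergence is strong by uniform convexity.

\emph{2.} If $\alpha\ge\lambda_1(\Omega)$, all multiples of a minimizer for $\lambda_1(\Omega)$ belong to $\cM_\alpha$. So $S_{\alpha,\beta}=+\infty$ for $\beta>0$.

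Now let $\beta>\beta^*$, and assume without loss of generality that $B_{3R}\subseteq\Omega$. By homogeneity and symmetry, $AU$ is a multiple of $a$. Since $P_{r_t}U(0)-P_1U(0)=t$, \eqref{mean} shows that $AU=a$. The Moser-type functions $v_t:=\chi_R\,(\zeta_{r_t}*U)\in C_c^\infty(\Omega)$ are bounded in $L^p$, and $v_t\ge t-C$ in $B_{r_t}$ for large $t$. By Lemma \ref{cut},
$$\|Av_t\|_p\le\|\zeta_{r_t}*a\|_{L^p(B_{2R})}+C\le t^{1/p}+C.$$
Thus $E(v_t)\le t+o(t)$, and $S_{\alpha,\beta}\ge\exp\big((\beta/\beta^*-1)t-o(t)\big)\to+\infty$.
\end{proof}

\appendix
\section{Appendix: Two pointwise estimates}
Take a nonzero radial $\psi^0\in C_c^\infty(B_1)$ with nonnegative Fourier transform. Let $\psi$ be a multiple of $(-\Delta)^n\psi^0$ if $i=0$, and of $\nabla(-\Delta)^n\psi^0$ if $i=1$. Put $\psi_r=r^{-n}\psi(\cdot/r)$. Taking Fourier transforms, we see that the multiple can be chosen so that
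\begin{equation}\label{cald}
Au=\int_0^\infty r^{-s}\,\psi_r*u\,\frac{dr}r
\end{equation}
for test functions. By duality, \eqref{cald} holds in the sense of distributions whenever $\fint_{B_R}|u|=O(\log R)$, and pointwise if such a $u$ is smooth. The moments of $\psi$ of order less than $2n$ vanish, so
\begin{equation}\label{moment}
|\psi_r*u(x)|\le Cr^{2n}\sup_{B_r(x)}|\nabla^{2n}u|.
\end{equation}

\begin{proof}[Proof of Lemma \ref{chain}]
Let $f=Au$. Since $M(\zeta_r*f)\le CMf$, by mollifying and passing to the limit we may assume that $u$ is smooth. Fix $x$, and put $\tilde T(z)=T(z)-T'(u(x))z$ and $\delta=r^sMf(x)$. By \eqref{cald},
$$\cR(x)=\int_0^\infty r^{-s}\,\Xi(r)\,\frac{dr}r,\qquad\Xi(r):=\psi_r*\tilde T(u)(x).$$
For the first estimate it suffices to show that, for some $\vartheta>0$,
\begin{equation}\label{goal}
|\Xi(r)|\le C\lambda^{-1}\min(\delta^{1+\vartheta},\delta^{1/2}).
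\end{equation}
By parts \emph{1} and \emph{3} of Lemma \ref{basic}, if $c$ is small then
\begin{equation}\label{JN}
\fint_{B_r(x)}e^{c|u-u(x)|}\le C(1+\delta)^{1/2}.
\end{equation}
Since $|\Xi(r)|\le C\lambda^{-1}\fint_{B_r(x)}|u-u(x)|^2$, this proves \eqref{goal} for $\delta\ge1$.

For $\delta\le1$, write $u=y+z$ with $y=P_ru$ and $z=I_rf$. By Lemma \ref{basic}, in $B_r(x)$ we have
$$|y-u(x)|\le C\delta^{1/n},\qquad r^j|\nabla^jy|\le C\delta^{\min(1,j/n)}.$$
The same lemma gives $\fint_{B_r(x)}|z|^\gamma\le C\delta^\gamma$ for $1\le\gamma<q$, and shows that all moments of $z$ on $B_r(x)$ are bounded. By H\"older's inequality, $\fint_{B_r(x)}z^2\le C\delta^{1+\vartheta}$ for some $\vartheta\in(0,1/n]$. Since $|\tilde T'(y)|\le C\lambda^{-1}\delta^{1/n}$, we get
$$\fint_{B_r(x)}|\tilde T(u)-\tilde T(y)|\le\frac C\lambda\fint_{B_r(x)}\big(\delta^{1/n}|z|+z^2\big)\le\frac C\lambda\,\delta^{1+\vartheta}.$$
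Next, $\nabla^{2n}(\tilde T(y))$ is the sum of $\tilde T'(y)\nabla^{2n}y$ and of terms $T^{(l)}(y)\nabla^{j_1}y\cdots\nabla^{j_l}y$ with $l\ge2$ and $j_1+\dots+j_l=2n$. Each of these is bounded by $C\lambda^{-1}r^{-2n}\delta^{1+1/n}$. So \eqref{moment} completes the proof of \eqref{goal}.

Now suppose that $T$ is affine on $(-\infty,\lambda]$ and $u(x)<\lambda$. Then $\tilde T$ is constant on $(-\infty,\lambda]$, and \eqref{JN} gives
$$|\Xi(r)|\le\frac C\lambda\fint_{B_r(x)}(u-\lambda)_+^2\le\frac C\lambda\,e^{-c(\lambda-u(x))}(1+\delta)^{1/2}.$$
A weighted geometric mean of this bound and \eqref{goal} yields
$$|\Xi(r)|\le C\lambda^{-1}e^{-c'(\lambda-u(x))}\min(\delta^{1+\vartheta/2},\delta^{1/2}),$$
and the second estimate follows by integration.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cut}]
By scaling we may take $r=1$. For $R\ge1$ we have $\omega(0,R)\le CR^\theta\sigma$. Since $\theta<1$, \eqref{rep} and \eqref{lin} give
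\begin{equation}\label{growth}
\fint_{B_R}|u|\le CR^\theta\sigma,\qquad R\ge1.
\end{equation}
By \eqref{cald}, the function to be estimated is
$$\int_0^\infty t^{-s}\int\psi_t(x-y)\big(\chi(y)-\chi(x)\big)u(y)\,dy\,\frac{dt}t .$$
Consider first $t\ge1/8$. If $|x|\le3$, this range contributes at most $C\sigma$, by \eqref{growth} and $\theta<s$. If $|x|>3$, only $t\ge|x|-2$ and $y\in B_2$ matter, and the contribution is at most $C\sigma|x|^{-n-s}$.

The range $t<1/8$ contributes only if $7/8\le|x|\le17/8$. Here we split $u=P_{1/8}u+I_{1/8}f$. By \eqref{growth}, $\|P_{1/8}u\|_{C^{2n}(B_3)}\le C\sigma$, so \eqref{moment} bounds the contribution of the first term by $C\sigma$. The second term contributes $\int_{\Sigma_1}k(x,z)\cdot f(z)\,dz$, where
$$k(x,z)=\int_0^{1/8}t^{-s}\int\psi_t(x-y)\big(\chi(y)-\chi(x)\big)(\chi_{1/8}K)(z-y)\,dy\,\frac{dt}t .$$
Let $\ell=|x-z|$. For $t<\ell/2$, \eqref{moment} bounds the inner integral by $Ct^{2n}\ell^{1+s-3n}$. For $t\ge\ell/2$ it is at most $Ct^{1+s-n}$. Integrating in $t$, we get $|k(x,z)|\le C\ell^{1/2-n}$, as required.
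\end{proof}

\end{document}
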